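\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\lr}{\leftrightharpoons}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\src}{\mathrm{src}}
\newcommand{\snk}{\mathrm{snk}}

\title{Incremental Roundtrip Oracles, Emulators, and\\ Directed Girth Approximation in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The roundtrip metric of a directed graph can be approximated within a polylogarithmic factor in near-linear time, but the known algorithms need the whole graph in advance. When edges arrive one at a time, the best bound we know for this guarantee is the $\tilde O(mn)$ time of maintaining all distances.

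We show that almost-linear time suffices. For an $n$-vertex directed graph with polynomially bounded positive integer weights that undergoes $m$ edge insertions, we maintain the following in $m^{1+o(1)}$ total time:
\begin{itemize}
\item \textbf{Roundtrip distance oracle:} stretch $\polylog n$ and query time $n^{o(1)}$.
\item \textbf{Roundtrip emulator:} stretch $\polylog n$ and $n^{1+o(1)}$ edges.
\item \textbf{Girth:} a $\polylog n$-approximation of the weight of the shortest directed cycle.
\end{itemize}
The algorithms are randomized and assume an oblivious adversary. Their outputs determine the strongly connected components and whether a cycle exists. Those two special cases were first solved in almost-linear time in [Chen, Kyng, Liu, Meierhans, Probst Gutenberg STOC'24].

Our main tool is a covering of short cycles by small clusters in which vertices rarely change cluster. We show that a solution to a semidefinite relaxation of this covering problem exists in hindsight, and we learn one online.
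\end{abstract}

\section{Introduction}

One-way distances in a directed graph have no sparse approximation. Roundtrip distances $d(u\lr v)=d(u,v)+d(v,u)$, introduced by Cowen and Wagner \cite{CW04}, do. They admit spanners, emulators and distance oracles \cite{RTZ08}, now with the same stretch--size tradeoff as the Thorup--Zwick structures for undirected graphs \cite{CL26}.

Much recent work concerns the time needed to build these structures, and the related problem of approximating the girth. Pachocki et al.\ \cite{PRSTV18} obtained ratio $O(k\log n)$ in $\tilde O(mn^{1/k})$ time, which gives a polylogarithmic ratio in near-linear time. Chechik, Liu, Rotem and Sidford \cite{CLRS20} obtained $O(k\log k)$ in $\tilde O(m^{1+1/k})$ time. Small ratios were studied in \cite{DV20,CL21} and by Harbuzova, Jin, Vassilevska Williams and Xu \cite{HJVX24}, whose paper is our starting point. They compute a $3$-roundtrip spanner in $\tilde O(m\sqrt n)$ time, a $(2k-1)$-roundtrip emulator for $k\ge3$ in $\tilde O(n^2)$ time, and a $4$-approximation of the girth in $\tilde O(mn^{1/3})$ time.

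All of these algorithms are static. In undirected graphs, distances can be maintained under edge insertions with polylogarithmic stretch and update time \cite{FNP23}. In directed graphs, even noticing the first cycle is difficult. A long line of work led to $\tilde O(m\sqrt n)$ and then $\tilde O(m^{4/3})$ total time for that task \cite{BC18,BK20}, before Chen et al.\ \cite{CKLMP24} reached $m^{1+o(1)}$ with an interior point method. Their algorithm also maintains strongly connected components. It therefore decides whether $d(u\lr v)$ is finite, but it does not distinguish short cycles from long ones. Running it once per weight scale gives only ratio $O(n)$.

\begin{center}
\emph{Question: Can the roundtrip metric be approximated in almost-linear time\\ when the graph is revealed one edge at a time?}
\end{center}

\subsection{Our Results}

We answer this question affirmatively. The input is a directed graph on $n$ vertices that starts empty and receives $m$ edges with integer weights in $[1,W]$. The insertion sequence is independent of the algorithm's random choices. All guarantees hold with high probability, simultaneously after every insertion.

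\begin{theorem}\label{thm:oracle}
There is a data structure with total update time $m^{1+o(1)}\log(nW)$ that, given $u$ and $v$, returns in $n^{o(1)}\log(nW)$ time a value between $d(u\lr v)$ and $\polylog n\cdot d(u\lr v)$.
\end{theorem}

To our knowledge, no algorithm polynomially faster than $mn$ was known even for stretch $n^{o(1)}$; see Table~\ref{tab:results}. The oracle can also be kept in the form of a sparse graph.

\begin{theorem}\label{thm:emulator}
A $\polylog n$-roundtrip emulator with $n^{1+o(1)}\log(nW)$ edges can be maintained explicitly in $m^{1+o(1)}\log(nW)$ total time.
\end{theorem}

Querying each new edge gives a metric version of incremental cycle detection.

\begin{theorem}\label{thm:girth}
A $\polylog n$-approximation of the girth can be maintained in $m^{1+o(1)}\log(nW)$ total time.
\end{theorem}

For polynomially bounded weights, these running times are optimal up to $m^{o(1)}$. The ratio is not optimized, and our proof gives $O(\log^{53}n)$. We do not improve the static tradeoff. In particular, the question in \cite{CLRS20,HJVX24} of achieving ratio $O(k)$ in $\tilde O(mn^{1/k})$ time is not resolved here.

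\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|}\hline
\textbf{Citation}&\textbf{Setting}&\textbf{Ratio}&\textbf{Total time}\\\hline
Pachocki et al.\ \cite{PRSTV18}&static&$O(k\log n)$&$\tilde O(mn^{1/k})$\\\hline
Chechik et al.\ \cite{CLRS20}&static&$O(k\log k)$&$\tilde O(m^{1+1/k})$\\\hline
Bernstein \cite{Ber16} (all pairs)&incremental&$1+\eps$&$\tilde O(mn/\eps)$\\\hline
Chen et al.\ \cite{CKLMP24} (components)&incremental&$O(n)$&$m^{1+o(1)}$\\\hline
\textbf{New}&incremental&$\polylog n$&$m^{1+o(1)}$\\\hline
\end{tabular}
\caption{Approximating the roundtrip metric and the girth with polynomially bounded weights.}
\label{tab:results}
\end{table}

\subsection{Paper organization}

Section~\ref{sec:prelim} states the tools we import, and Section~\ref{sec:overview} explains the approach. Section~\ref{sec:reduction} derives the three theorems from a clustering theorem. Section~\ref{sec:filter} builds a subroutine, which Section~\ref{sec:cluster} uses to prove the clustering theorem. Section~\ref{sec:conclusion} lists open problems.

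\section{Preliminaries}\label{sec:prelim}

We assume that the input has no loops or parallel edges, that $m$ is known, and that $n\le 2m$. Time $t$ is the moment after the $t$-th insertion, and $d_t$ denotes distance at that time. An $\alpha$-\emph{roundtrip emulator} of $G$ is a weighted directed graph $H$ on the same vertices with $d_G(u\lr v)\le d_H(u\lr v)\le\alpha\, d_G(u\lr v)$ for all $u,v$.

Throughout, $N=\Theta(m\log m)$ is a global size parameter, which we may assume is large. We set
\[
\lambda=\lceil C\log N\rceil,\qquad \kappa=\exp(\log^{0.995}N),\qquad B=\lceil\exp(\log^{0.998}N)\rceil,\qquad K=\lambda^{53},
\]
where $C$ is a large constant. High probability means $1-N^{-c}$ for any desired constant $c$, even when we work in a small subgraph. The notation $\|\cdot\|$ is the Euclidean norm.

We use two data structures as black boxes.

\begin{lemma}[{\cite[Theorem 1]{Liu25}}]\label{lem:sssp}
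Let a directed graph with source $s$ undergo $m$ edge insertions with integer lengths in $[1,W]$, and let $\eps\ge\exp(-\log^{0.99}m)$. A deterministic algorithm explicitly maintains estimates $d(s,v)\le\tilde d(s,v)\le(1+\eps)d(s,v)$ for all $v$ in $m^{1+o(1)}\log W$ total time.
\end{lemma}

\begin{lemma}[Min-ratio cycle solver {\cite{CKLMP24}}; see {\cite[Section 2.2]{Liu25}}]\label{lem:solver}
There is $\gamma=\exp(O(\log^{167/168}N\log\log N))$ such that the following holds for parameters $q,\Gamma,\eps>0$. Consider a graph with $N^{O(1)}$ edges, each with a weight $w_e>0$ and a gradient $g_e$, all numbers being quasipolynomially bounded. A deterministic data structure maintains a signed circulation $f$, initially zero, under two operations.
\begin{itemize}
\item \emph{Insert} adds an edge with zero flow.
\item \emph{Step} either adds to $f$ a circulation $\Delta$ with $\sum_e w_e|\Delta_e|=\Gamma$ and $g^\top\Delta\le-q\Gamma$, or certifies that every circulation has $g^\top\Delta\ge-q\gamma\sum_e w_e|\Delta_e|$.
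\end{itemize}
After a step it reports some edges and their flows. The weights and gradients of these edges may then be changed. Every edge satisfies $w_e|f_e-\bar f_e|\le\eps$, where $\bar f_e$ is its last reported flow (initially zero). In $t$ steps at most $t\Gamma/(\eps q)$ edges are reported. Each operation and each reported edge costs $\gamma$ amortized time, and $f$ can be output in time $\gamma$ per edge.
\end{lemma}

Note that $(\gamma\lambda)^{O(1)}\le\kappa$ and $\kappa^{O(1)}\le B=N^{o(1)}$.

\paragraph{Sketches.}
Let $\Pi$ be a matrix with $\lambda$ rows of independent standard Gaussians. For any $N^{O(1)}$ vectors $w$ chosen independently of $\Pi$, with high probability
\begin{equation}\label{eq:norm}
0.9\|w\|^2\le\|\Pi w\|^2/\lambda\le1.1\|w\|^2 .
\end{equation}
The \emph{sketch} $\sk(w)$ is $\Pi w$ with each coordinate clipped to $[-3\lambda,3\lambda]$. Applying \eqref{eq:norm} to $w$, $w'$ and $w-w'$ gives
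\begin{align}
\|\sk(w)-\sk(w')\|_\infty&\le\lambda\|w-w'\|,\label{eq:upper}\\
\|\sk(w)-\sk(w')\|_\infty&\ge\|w-w'\|/2\qquad\text{if }\|w\|,\|w'\|\le3.\label{eq:lower}
\end{align}

\paragraph{Shifted grids \cite{Cha98}.}
The \emph{$\rho$-grids} in $\mathbb R^\lambda$ are the $\lambda+1$ axis-parallel grids of side $(\lambda+1)\rho$ shifted by $j\rho(1,\dots,1)$, for $j=0,\dots,\lambda$. A set of $\ell_\infty$-diameter less than $\rho$ is cut in each coordinate by at most one of them. So it lies in a single cell of some grid.

\section{Technical Overview}\label{sec:overview}

\subsection{Previous Work}

Rescale so that we are looking for closed walks of length at most $1$, which we call \emph{short}. The algorithms of \cite{CLRS20,CL21,HJVX24} compute distances to and from random pivots. Vertices on a common short walk have nearly the same distances, so the pivots rule out most pairs and confine the search to small subgraphs.

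Bernstein and Chechik \cite{BC18} use pivots in this way for incremental cycle detection. The difficulty is to recurse. With $s$ pivots, the vector of distances of a vertex may change $s$ times, and each change may send the vertex to a new subproblem. The subproblems shrink by a factor $s^{O(1)}$, but each vertex enters $s^{\Omega(1)}$ of them. The recursion then has polynomial overhead.

\subsection{Our Techniques}

We construct subproblems that are $B$ times smaller, while an average vertex enters only $\kappa=B^{o(1)}$ of them.

\paragraph{A stable solution exists in hindsight.}
Suppose the insertions were known. We show how to give each vertex a \emph{signature}, a \emph{class} and a \emph{rank} of polylogarithmic range, which change appreciably only polylogarithmically often. Classes are small. Apart from a small error, two rules hold.
\begin{enumerate}
\item Vertices with similar pivot distances have equal signatures.
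\item If $d(u,v)$ is small and $u,v$ have equal signatures, then the rank does not decrease from $u$ to $v$, and it increases noticeably if their classes differ.
\end{enumerate}
Together the rules keep a short walk within one class.

\paragraph{Learning it online.}
Represent signatures and classes by vectors. Both rules become linear in the ranks and the two Gram matrices, and small classes become an eigenvalue bound. We maintain a hypothesis by minimizing past violations plus a matrix entropy. One convexity inequality bounds both the number of violations and the movement of the vectors. The clusters are grid cells in a sketch of the class vectors.

Entropy regularization with capped eigenvalues appears in \cite{WK08}, and sketched matrix multiplicative weights in \cite{AK16}. Related relaxations of directed cuts and orders appear in \cite{ACMM05,HKS12}. The goal of rarely changing clusters resembles online repartitioning \cite{ABLPS20}.

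\paragraph{Between updates of the hypothesis.}
We can recompute the hypothesis only $N^{o(1)}$ times, so in between we repair violations locally. For the first rule, we move two disagreeing points toward each other. The second rule concerns implicit pairs joined by paths. For it we build a filter that keeps a function nearly Lipschitz with few changes, or else exhibits many disjoint violations. In both cases, many repairs imply that the next hypothesis makes substantial progress.

\section{Oracle, Emulator, and Girth from Stable Clusters}\label{sec:reduction}

An \emph{instance of size $n$} is an incremental directed graph on $n\le N$ vertices, with total degree at most $4$, whose lengths are multiples of $1/(3N)$ in $(0,1]$. Our main technical result is the following.

\begin{theorem}[Stable clustering]\label{thm:cluster}
For an instance of size $n>B^{11}$, one can choose at most $B^{10}$ pivots and maintain $(1+1/K)$-approximate distances $\tilde d$ to and from them, along with a family of vertex sets called clusters. With high probability the total time is $n\cdot N^{o(1)}$ and the following hold.
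\begin{enumerate}
\item After every insertion, each short walk either lies in a cluster or contains a vertex $v$ with $d(v,p),d(p,v)\le K$ for some pivot $p$.
\item After every insertion, each cluster has at most $n/(2B)$ vertices, and each vertex is in at most $(\lambda+1)^2$ clusters.
\item Vertices may join and leave clusters, and the total number of joins is at most $\kappa n/4$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:oracle}, \ref{thm:emulator} and \ref{thm:girth}]
\emph{Normalization.}
Give each input vertex $x$ a binary out-tree and a binary in-tree, both rooted at $x$, with depth $\lceil\log_2m\rceil$ and edges of weight zero. We call $x$ the \emph{owner} of their nodes. An input edge $(x,y)$ joins an unused leaf of the out-tree of $x$ to an unused leaf of the in-tree of $y$. We create tree nodes only when needed, and take $N=O(m\log m)$ to bound their number. Every nontrivial closed walk through a node passes through its owner.

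For each power of two $R\le4nW$, discard the edges heavier than $R$ and give an edge of weight $w$ the length $(\lfloor wN/R\rfloor+1)/(3N)$. This is an instance of size $N$. If $d(u\lr v)\le R$, then $u$ and $v$ lie on a short walk, because two simple paths have at most $2N$ edges. Conversely, a walk of length $L$ has weight at most $3RL$.

\emph{Recursion.}
In an instance of size at most $B^{11}$, make every vertex a pivot and recompute all distances after each insertion. In a larger instance, apply Theorem~\ref{thm:cluster} and keep a child instance for each cluster. A child created for a cluster with $k$ vertices has size $2k$, with $k$ slots initially isolated. It holds the subgraph induced by all vertices that have been in the cluster since the child was created. When it runs out of slots, we replace it by a new child for the current cluster.

If a child created for $k$ vertices is replaced after $j$ further joins, then $j>k$, and its replacement has size at most $2(k+j)\le4j$. So the children of an instance of size $n'$ have total size at most $\kappa n'$, and each has size at most $n'/B$. The depth is $O(\log^{0.002}N)$. The total size of all instances, and hence the total time, is $N^{1+o(1)}$. Each child uses fresh randomness, of which its input is independent.

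\emph{Bunches.}
The root instance is \emph{current} for every vertex $v$. A child is current for $v$ if its parent is, $v$ now belongs to its cluster, and it has not been replaced. At most $\lambda^{O(\log^{0.002}N)}=N^{o(1)}$ instances per scale are current for $v$.

For an input vertex $v$, and for each pivot $p$ of each instance current for $v$, put the owner $x$ of $p$ in the \emph{bunch} of $v$ with value $3R(\tilde d(v,p)+\tilde d(p,v))$, if this is finite. The value is at least $d(v\lr x)$. We recompute the scale-$R$ part of the bunch whenever a membership, child or estimate involving $v$ changes. This costs $N^{1+o(1)}$ per scale.

Let $R/2<d(u\lr v)\le R$, and take a short walk through $u$ and $v$. Follow it down the recursion as long as it lies in a cluster. We reach an instance, current for both $u$ and $v$, with a pivot within distance $K+1$ of both in both directions. So the two bunches share a vertex whose value is at most $9KR$ in each.

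\emph{Outputs.}
For $u\ne v$, the oracle returns the least sum of two values of a common bunch vertex, or $\infty$ if there is none. Its stretch is at most $36K$. The emulator joins $v$ to each vertex of its bunch in both directions, with the value as the weight. Its stretch is at most $72K$. For the girth, query the endpoints of each inserted edge and keep the least answer. No answer is below the girth, and the last inserted edge of a shortest cycle gives an answer at most $36K$ times the girth.
\end{proof}

\section{An Incremental Lipschitz Filter}\label{sec:filter}

Given target values $z_v$, we want nearby values $x_v$ that cannot drop quickly along a directed path. Raising every value to $\max_u(z_u-d(u,v))$ does not work, since one bad target could change all values. The next lemma charges changes to disjoint violations. Its proof follows the interior point framework of \cite{CKLPPS22,BLS23}, with Liu's idea of reading dual values from auxiliary edges \cite{Liu25}.

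\begin{lemma}[Filter with budget $P$]\label{lem:filter}
Let $1\le P\le M\le N^2$ and $1\le Z\le N^2$. A directed graph grows by at most $M$ insertions of nodes and edges. Edge lengths lie in $[N^{-2},3]$, and each node $v$ arrives with a target $z_v\in[-Z,Z]$. A deterministic algorithm maintains values $x_v$, initially $z_v$. After each insertion it does one of the following.
\begin{itemize}
\item It ensures that $x_u-x_v\le d(u,v)+4$ for all $u,v$.
\item It stops and outputs $P$ node-disjoint pairs $(u,v)$ with $z_u-z_v>d(u,v)+2$.
\end{itemize}
It makes at most $50\gamma Z^2P$ changes to the values and takes $Z^2M\cdot N^{o(1)}$ total time.
\end{lemma}

\begin{proof}
Add a root with an edge to each node. In a circulation $f$, let $h_v$ be the signed flow on the root edge of $v$. Write $\ell_e$ for the length of a graph edge. Put $\alpha=P/(M\lambda)$, $\beta=1/\ln N$ and $\delta=N^{-10}$, and let $\psi(h)=\sqrt{h^2+\alpha^2}-\alpha+h^2/2$. On circulations with $f_e>-\delta$ on all graph edges, define
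\[
\Phi(f)=\sum_e\Big(\ell_ef_e+\frac\alpha\beta\big((f_e+\delta)^{-\beta}-\delta^{-\beta}\big)\Big)+\sum_v\big(\psi(h_v)-z_vh_v\big).
\]
Initially $\Phi=0$, and insertions do not change $\Phi$. Each barrier term is at least $-O(\alpha\log N)$, and each node term is at least $-Z^2/2$. So while $\Phi\le0$, we have $\exp(-O(\log^2N))\le f_e+\delta\le N^{O(1)}$ and $|h_v|\le N^{O(1)}$.

Run Lemma~\ref{lem:solver} with $q=1/(2\gamma)$ and $\Gamma=\eps=\alpha q/\lambda$. The gradients are the partial derivatives of $\Phi$ at the last reported flows $\bar f_e,\bar h_v$. A graph edge has weight $w_e=\alpha(\bar f_e+\delta)^{-1-\beta}$, so $g_e=\ell_e-w_e$. A root edge has weight $1$. After each insertion, call \emph{Step} until it returns a certificate. Stop once $\lceil12Z^2P/(q\Gamma)\rceil$ steps have succeeded in total. Output $x_v=z_v-\hat h_v$, where $\hat h_v$ starts at zero and is reset to $\bar h_v$ whenever they differ by at least $1/2$.

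\emph{Progress.}
During a step, the flow on each edge stays within $2\eps/w_e$ of its last reported value. On a graph edge this is $O(q/\lambda)(\bar f_e+\delta)$, since $(\bar f_e+\delta)^\beta=O(1)$. On a root edge we use $\psi''\le2/\alpha$. In both cases the partial derivative stays within $qw_e/2$ of $g_e$. Hence the step remains in the domain and lowers $\Phi$ by at least $q\Gamma/2$.

\emph{Certificates.}
Suppose the solver returns a certificate. Give each edge cost $g_e+w_e/2$ forward and $-g_e+w_e/2$ backward. There is no negative cycle. So there is a potential $y$, zero at the root, with $|g_e-(y_u-y_v)|\le w_e/2$ on every edge $e=(u,v)$. Graph edges give $y_u-y_v\le\ell_e$. Root edges give $|y_v-z_v+\psi'(\bar h_v)|\le1/2$. Since $|\psi'(h)-h|\le1$, we get $|x_v-y_v|\le2$, which proves the first guarantee.

\emph{Stopping.}
When we stop, $\Phi\le-6Z^2P$. Decompose the positive part of $f$ on graph edges into cycles and at most $M$ paths, each path going from a node of positive net outflow to a node of negative net outflow. Dynamic trees give the endpoints and lengths of these paths in $O(M\log M)$ time \cite{ST83}. Call a path from $u$ to $v$ \emph{violating} if $z_u-z_v$ exceeds its length plus $2$. Take a maximal matching among the endpoint pairs of violating paths, and let $U$ be its node set.

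Use $\psi(h)\ge|h|-\alpha+h^2/2$. A unit of flow on a path contributes its length plus $2-z_u+z_v$ to $\sum_e\ell_ef_e+\sum_v(|h_v|-z_vh_v)$. This is negative only for violating paths. Each of those has an endpoint in $U$ and contributes at least $-2Z$ per unit. The barriers and the terms $-\alpha$ contribute at least $-P$ in total. Discarding the negative flows, each smaller than $\delta$, causes an error of at most $1$. Therefore
\[
\Phi\ge\sum_{v\in U}\big(h_v^2/2-2Z|h_v|\big)-2P\ge-2Z^2|U|-2P.
\]
It follows that $|U|\ge2P$, so the matching has at least $P$ pairs.

\emph{Cost.}
A step moves $h$ by at most $\Gamma$ in $\ell_1$, so its total movement is at most $25\gamma Z^2P$. Each change to a value requires movement at least $1/2$. There are $O(Z^2M\lambda\gamma^2)$ steps, which gives the running time.
\end{proof}

\section{Stable Clustering in Almost-Linear Time}\label{sec:cluster}

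We now prove Theorem~\ref{thm:cluster}. In this section $V$ is the vertex set of the instance and $n=|V|$. We use the parameters
\[
s=B^{10},\quad c=n/B^2,\quad P=\lceil c\rceil,\quad T=\lambda^{160}B^2,
\]
\[
\Lambda=\lambda^{14},\quad\eta=\theta=\lambda^{-15},\quad Z=\lambda^{24},\quad D=\lambda^{50},\quad Q=\lambda^{80}.
\]
In particular, $\lambda^{160}n\le TP\le2\lambda^{160}n$.

\subsection{Main Algorithm}

\paragraph{Labels and groups.}
Sample $s$ pivots uniformly and independently. Maintain distances to and from them by Lemma~\ref{lem:sssp} with $\eps=1/K$. The \emph{label} of $v$ has one coordinate for each pivot and direction. It is the least estimate seen so far, rounded down and capped at $K$. Thus each coordinate is within $1$ of the true distance capped at $K$. A label changes at most $2sK$ times, and the labels on a short walk have $\ell_\infty$-diameter at most $3$.

A vertex is \emph{finished} once both of its coordinates for some pivot are below $K$. Until then it is \emph{live}. A short walk through a finished vertex needs no cluster.

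The next lemma uses a randomized form of Indyk's partition for $\ell_\infty$ \cite{Ind01}, together with the logarithmic method \cite{BS80}.

\begin{lemma}\label{lem:groups}
In $n\cdot N^{o(1)}$ total time we can explicitly maintain \emph{groups} of live vertices such that, with high probability, the following always hold. Each vertex is in at most $\lambda^2$ groups. The labels in a group have $\ell_\infty$-diameter at most $24\lambda^2$. Every set of live vertices whose labels have diameter at most $3$ lies in a group.
\end{lemma}

\begin{proof}
Build a tree for a static point set as follows. Let $o$ be its coordinatewise median. For each of the $4s$ signed coordinates $j$, draw $\delta_j\sim\mathrm{Exp}(1)$. A point $x$ goes to child $j$ for the first $j$ with $(x-o)_j>12\lambda(\lambda-\delta_j)$. If there is no such $j$, it stops at this node. Recurse on the nonempty children. With high probability all $\delta_j\le\lambda$. Then each child has at most half of the points, and the depth is at most $\lambda$. Other points can be routed by the same rules, and are dropped if sent to a missing child. Points that stop at one node have diameter at most $24\lambda^2$.

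Consider the box of radius $3$ around a point of the static set. At a node, condition on the first half-space that meets the box. By memorylessness, it fails to contain the box with probability at most $6/(12\lambda)$. So the whole box stops at one node with probability at least $1/2$. With high probability this happens in one of $\lambda$ independent trees.

Now list all labels in order of creation, and split the list into blocks according to the binary expansion of its length. Build $\lambda$ trees for each block, and route all later labels through them. A group consists of the live vertices whose current labels stop at a given node. For a set of labels of diameter at most $3$, apply the previous paragraph to the oldest one. There are $n\cdot N^{o(1)}$ labels, and each is processed in $O(\lambda^2)$ trees.
\end{proof}

\paragraph{The hypothesis.}
The algorithm records \emph{losses} in \emph{rounds}, at most $P$ losses per round. It declares failure if it completes $T$ rounds. Losses refer to \emph{copies} of vertices, drawn from a pool of $n'=n+\lceil2TP/Q\rceil$ indices. Each vertex has one current copy.

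A \emph{hypothesis} is a triple $h=(X,Y,\mu)$. Here $X$ and $Y$ are symmetric $n'\times n'$ matrices with $0\preceq X\preceq2n'I$ and $0\preceq Y\preceq cI$, and $\mu\in[-\Lambda,\Lambda]^{n'}$. Let $a_\xi$ and $b_\xi$ be the rows of $X^{1/2}$ and $Y^{1/2}$ for a copy $\xi$. There are three kinds of loss, each affine in $h$:
\begin{align*}
\text{equality:}\quad&\|a_\xi-a_\zeta\|^2;\\
\text{order:}\quad&\|b_\xi-b_\zeta\|^2-(\mu_\zeta-\mu_\xi)-\Lambda\|a_\xi-a_\zeta\|^2;\\
\text{norm:}\quad&\|a_\xi\|^2-1,\quad\|b_\xi\|^2-1,\quad\text{or}\quad1-\|b_\xi\|^2.
\end{align*}
An equality or order round is given by a list of $P$ vertex pairs $(u,v)$. We go through the list and record the loss for the current copies $\xi$ of $u$ and $\zeta$ of $v$. As soon as a copy has appeared in $Q$ equality or order losses, we \emph{retire} it and give its vertex an unused copy. There are at most $2TP/Q$ retirements, so the pool suffices.

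For $k\ge2$, let $\phi_k(x)=x\ln x+(k-x)\ln\frac{k-x}{k-1}$. Its minimum on $[0,k]$ is $\phi_k(1)=0$. Define
\[
F(h)=\tr\phi_{2n'}(X)+\tr\phi_c(Y)+\|\mu\|^2,\qquad
L_i(h)=F(h)+\theta\sum_{\ell\text{ recorded in rounds }1,\dots,i}\ell(h).
\]
The hypothesis after $i$ rounds is the minimizer $h_i$ of $L_i$. We access its matrices only through sketches of the rows, as explained in Section~\ref{sec:cost}.

Call a hypothesis \emph{regular} if
\[
\sum_{\xi:\|a_\xi\|>3}\|a_\xi\|^2\le2P,\qquad\sum_{\xi:\|b_\xi\|>3}\|b_\xi\|^2\le2P,\qquad|\{\xi:\|b_\xi\|<1/2\}|\le P.
\]
In a regular hypothesis at most $P$ copies are \emph{long}, meaning that $\|a_\xi\|>3$ or $\|b_\xi\|>3$.

To reach a regular hypothesis, estimate all squared norms by \eqref{eq:norm} with a fresh matrix. Suppose the estimates of $\|a_\xi\|^2$ that are at least $5$ sum to at least $3P/2$. Take a minimal set of them with that sum, and record a round of losses $\|a_\xi\|^2-1$. Otherwise try the same for $b$. Otherwise, if $P$ estimates of $\|b_\xi\|^2$ are at most $0.4$, record $1-\|b_\xi\|^2$ for these $P$ copies. Repeat until no case applies. By \eqref{eq:norm}, the hypothesis is then regular.

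\paragraph{Batches.}
A \emph{batch} begins by making the hypothesis regular, and the hypothesis is fixed until the batch ends. We write $a_v,b_v,\mu_v$ for the data of the copy of $v$ at the start of the batch. Draw a fresh sketch $\sk$ and give each live vertex the point $p(v)=\sk(a_v)$. These points will move during the batch.

The \emph{cell graph} has a node $(v,\mathcal C)$ for each cell $\mathcal C$ of the $2\eta$-grids that has contained $p(v)$ during the batch. For each edge $(u,v)$ of the instance, it has an edge of the same length from $(u,\mathcal C)$ to $(v,\mathcal C)$ whenever both nodes exist. A node is \emph{current} if $v$ is live and $p(v)\in\mathcal C$.

We run $4\lambda$ filters on the cell graph. For each $i\in[\lambda]$ and each sign there are two:
\begin{itemize}
\item A \emph{testing filter} with budget $7(\lambda+1)P$, lengths multiplied by $3$, and targets
\[z_{(v,\mathcal C)}=3\big(\lambda^9\mu_v\pm2\lambda^3\sk(b_v)_i\big).\]
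\item An \emph{output filter} with budget $\gamma\lambda^{52}P$, the original lengths, and targets
\[z_{(v,\mathcal C)}=\lambda^9\mu_v\pm\lambda^2\sk_0(b_v)_i.\]
\end{itemize}
All targets lie in $[-Z,Z]$. The sketch $\sk_0$ is drawn once and used in all batches, which keeps the clusters stable. It never influences a round. Thus \eqref{eq:norm}--\eqref{eq:lower} apply to it as well as to the fresh sketches, and we assume below that they hold.

\paragraph{Clusters.}
Each copy $\xi$ has an \emph{anchor} in $\mathbb R^\lambda$. At the start of a batch, we set it to $\lambda^2\sk_0(b_\xi)$ if it is undefined or more than $1$ away from that point in $\ell_\infty$.

If no output filter has changed the value of a node $(v,\mathcal C)$, its \emph{position} is the anchor of the copy of $v$. Otherwise coordinate $i$ of its position is $(x^{i,+}-x^{i,-})/2$, where $x^{i,\pm}$ are its values in the two output filters for $i$. There is one cluster for each cell of the $8$-grids. It consists of the vertices that have a current node positioned in that cell.

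\begin{algorithm}[H]
\caption{Run at time $0$, after starting the first batch, and after every insertion}\label{alg:main}
Update the pivot distances, labels and groups\;
\While{a group contains $u,v$ with $p(u)_i-p(v)_i>\eta$ for some $i$\label{line:loop}}{
 Lower $p(u)_i$ and raise $p(v)_i$ by $\eta/4$; call this a \emph{move} on $(u,v)$\;
 \If{this batch has had $P$ moves}{Record their pairs as an equality round and start a new batch\;}
}
Pass the new nodes and edges of the cell graph to the testing filters\;
\If{a testing filter stops}{
 Record the order round from Lemma~\ref{lem:order}, start a new batch, and go to Line~\ref{line:loop}\;
}
Pass the new nodes and edges to the output filters, and update the clusters\;
\end{algorithm}

\subsection{Analysis of the filters and coverage}

A move creates at most $2(\lambda+1)$ nodes. Call a vertex \emph{exceptional} in a batch if it has moved or its copy is long. At most $3P$ vertices are exceptional, and together they have at most $5(\lambda+1)P$ nodes.

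\begin{lemma}\label{lem:order}
If a testing filter stops at time $t$, we can extract $P$ vertex-disjoint pairs $(u,v)$ with
\[
d_t(u,v)\le Z,\qquad\|a_u-a_v\|\le\lambda^{-13},\qquad\tfrac12\|b_u-b_v\|^2-(\mu_v-\mu_u)\ge\lambda^{-10}.
\]
\end{lemma}

\begin{proof}
Discard the output pairs that involve a moved vertex, or a copy for which the final norm test gave an estimate of at least $5$. There are at most $P$ such copies, and they include all long copies. So at most $5(\lambda+1)P$ pairs are discarded. Every other vertex has $\lambda+1$ nodes, so a greedy choice among the remaining pairs gives $P$ that are vertex-disjoint.

The nodes of a pair are joined by a path of length at most $2Z/3$, which gives the first bound. They therefore lie in the same cell, and \eqref{eq:lower} gives $\|a_u-a_v\|\le4\eta(\lambda+1)\le\lambda^{-13}$. Their targets differ by more than $2$, so \eqref{eq:upper} gives
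\[
\tfrac23<2\lambda^4\|b_u-b_v\|-\lambda^9(\mu_v-\mu_u)\le\tfrac2\lambda+\lambda^9\big(\tfrac12\|b_u-b_v\|^2-(\mu_v-\mu_u)\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:output}
No output filter stops. In one batch, the output filters make at most $\gamma^2\lambda^{O(1)}P$ changes.
\end{lemma}

\begin{proof}
The output filters run only when all testing filters satisfy their first guarantee. Consider nodes of non-exceptional vertices $u,v$ at distance $L$ in the cell graph. If an output filter could return this pair, then \eqref{eq:upper} gives
\[\lambda^3\|b_u-b_v\|-\lambda^9(\mu_v-\mu_u)>L+2.\]
By \eqref{eq:lower}, their targets in some testing filter differ by more than $3L+6$. That filter must have changed one of the two nodes.

Thus every pair that an output filter could return contains a node of an exceptional vertex or a node changed by a testing filter. There are $O(\gamma\lambda^{50}P)$ such nodes, fewer than the budget. The second statement follows from Lemma~\ref{lem:filter}.
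\end{proof}

\begin{lemma}\label{lem:cover}
When Algorithm~\ref{alg:main} returns, each short walk of live vertices lies in a cluster.
\end{lemma}

\begin{proof}
The vertices of the walk lie in a group, so their points $p(v)$ have diameter at most $\eta$. These points lie in one cell of the $2\eta$-grids, and the walk appears on current nodes of that cell. In each output filter, the values of these nodes differ by at most $5$. The position of an unchanged node is within $1$ of the vector of half-differences of its values. So the positions have diameter at most $7$ and lie in one cell of the $8$-grids.
\end{proof}

\subsection{Every round makes progress}

For hypotheses $h$ and $h'$, define
\[\dist^2(h,h')=\sum_\xi\big(\|a_\xi-a'_\xi\|^2+\|b_\xi-b'_\xi\|^2+(\mu_\xi-\mu'_\xi)^2\big).\]

\begin{lemma}\label{lem:convex}
Every hypothesis $h'$ satisfies $L_i(h')\ge L_i(h_i)+\dist^2(h_i,h')$.
\end{lemma}

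\begin{proof}
By first-order optimality, $L_i(h')-L_i(h_i)$ is at least the Bregman divergence of $F$. For scalars,
\[
\phi_k(x)-\phi_k(y)-\phi_k'(y)(x-y)\ge x\ln(x/y)-x+y\ge(\sqrt x-\sqrt y)^2.
\]
The first inequality drops a convex summand of $\phi_k$, and the second uses $\ln\sqrt{y/x}\le\sqrt{y/x}-1$. Take orthonormal eigenbases $(u_j)$ of $X'$ and $(v_l)$ of $X$. Apply the scalar inequality to each pair of eigenvalues, multiply by $\langle u_j,v_l\rangle^2$, and sum. This bounds the matrix divergence below by $\|X'^{1/2}-X^{1/2}\|_F^2$. The same holds for $Y$, and the divergence of $\|\mu\|^2$ is $\|\mu'-\mu\|^2$.
\end{proof}

\begin{lemma}\label{lem:gain}
The increase $L_i(h_i)-L_{i-1}(h_{i-1})$ is at least
\begin{itemize}
\item $\theta P/4$ in a norm round;
\item $\theta P\lambda^{-10}/2$ in an order round;
\item $\theta(P\lambda^{-33}/4-36k)$ in an equality round with $k$ retirements.
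\end{itemize}
\end{lemma}

\begin{proof}
Write $h=h_{i-1}$ and $h'=h_i$. By Lemma~\ref{lem:convex}, the increase is at least $\dist^2(h,h')+\theta\sum\ell(h')$, where the sum is over the new losses.

\emph{Norm rounds.}
A row $w$ chosen for being large has $\|w\|^2\ge4$, and the squared norms of the chosen rows sum to at least $P$. For every $w'$,
\[\|w'-w\|^2+\theta(\|w'\|^2-1)\ge\theta\big(\tfrac{\|w\|^2}{1+\theta}-1\big)\ge\theta\|w\|^2/2.\]
A row chosen for being small has $\|w\|^2\le1/2$. For it,
\[\|w'-w\|^2+\theta(1-\|w'\|^2)\ge\theta\big(1-\tfrac{\|w\|^2}{1-\theta}\big)\ge\theta/4.\]

\emph{Order rounds.}
The pairs are disjoint, so we treat each one separately. Let $e_a^2,e_b^2,e_\mu^2$ be the three contributions of its two copies to $\dist^2(h,h')$. Then
\[
\ell(h')\ge\tfrac12\|b_u-b_v\|^2-(\mu_v-\mu_u)-2\Lambda\|a_u-a_v\|^2-2e_b^2-\sqrt2e_\mu-4\Lambda e_a^2.
\]
We have $4\theta\Lambda\le1$ and $e_\mu^2-\sqrt2\theta e_\mu\ge-\theta^2/2$. By Lemma~\ref{lem:order}, the pair contributes at least $\theta(\lambda^{-10}-2\lambda^{-12}-\theta/2)\ge\theta\lambda^{-10}/2$.

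\emph{Equality rounds.}
Here the pairs may overlap. By \eqref{eq:upper}, each map $a_\xi\mapsto\sk(a_\xi)_j$ is $\lambda$-Lipschitz. Extend it by McShane's formula and clip, to get a $\lambda$-Lipschitz function $E_j:\mathbb R^{n'}\to[-3\lambda,3\lambda]$. Replay the moves and retirements in order, and track
\[\Psi=\sum_v\sum_{j=1}^\lambda\big(p(v)_j-E_j(a'_{\xi(v)})\big)^2,\]
where $\xi(v)$ is the copy of $v$ at that point in the list. Initially $\Psi\le\lambda^3\dist^2(h,h')$. A retirement raises $\Psi$ by at most $36\lambda^3$. A move recorded on copies $\xi,\zeta$ changes $\Psi$ by at most
\[
-\tfrac38\eta^2+\tfrac12\eta\lambda\|a'_\xi-a'_\zeta\|\le-\tfrac14\eta^2+\tfrac12\lambda^2\|a'_\xi-a'_\zeta\|^2.
\]
Since $\Psi\ge0$ at the end, $\dist^2(h,h')+\sum\ell(h')\ge P\eta^2/(4\lambda^3)-36k$. Multiply by $\theta\le1$.
\end{proof}

\subsection{A good hypothesis exists in hindsight}

The objects in this subsection are used only in the analysis. They may depend on the whole insertion sequence.

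Put $\tau=\lambda n/s$. Call $v$ \emph{sparse} at time $t$ if at most $\tau$ vertices $x$ satisfy $d_t(x,v),d_t(v,x)\le K/2$. The times at which $v$ is sparse form an initial interval. We first order the vertices by directed region growing, as in \cite{Sey95}. The important feature is that one ordering serves all times.

\begin{lemma}\label{lem:ordering}
There are a partition $V=V_1\cup\dots\cup V_J$ with $J\le\lambda$ and a map $\pi:V\to[n]$, determined by the insertion sequence, with the following properties.
\begin{enumerate}
\item At most $2\tau$ vertices of each $V_j$ share a value of $\pi$.
\item If $v$ is sparse at time $t$, and $x,y\in V_j$ satisfy $d_t(x,v),d_t(v,y)\le3D$, then $\pi(x)\le\pi(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a digraph $H$ with an arc $(x,y)$ whenever some \emph{witness} $(v,t)$ has $v$ sparse at time $t$ and $d_t(x,v),d_t(v,y)\le3D$. Fix one witness for each arc.

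We claim that for each $x$, at most $\tau$ vertices are within $\lambda^2$ arcs of $x$ in both directions. Choose such paths for all of these vertices, and take the witness $(v,t)$ with the latest time among their arcs. At time $t$, each of these arcs corresponds to a path of length at most $6D$. So all the vertices are within $21D\lambda^2\le K/2$ of $v$ in both directions. The claim follows because $v$ is sparse at time $t$. If there are no arcs, it follows from $\tau\ge1$.

We now split a set $U$ into ordered blocks, discarding some vertices. If $|U|\le2\tau$, it forms one block. Otherwise take any $x\in U$. By the claim, its out-ball or its in-ball of radius $\lambda^2$ in $H[U]$ has at most $(|U|+\tau)/2\le3|U|/4$ vertices. Since $(1+1/\lambda)^{\lambda^2}>n$, some smaller ball $A$ in that direction has a next layer of size at most $|A|/\lambda$. Discard this layer, and recurse on $A$ and on the rest. Place the blocks of $A$ last if it is an out-ball and first otherwise. No surviving arc goes to an earlier block.

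Charge the discarded layer evenly to $A$. A vertex is charged at most $\log_{4/3}n\le\lambda/2$ times, so at most half of the vertices are discarded. Let $V_1$ be the survivors from $U=V$, and let $\pi$ give their block numbers. Repeat on the discarded vertices to get $V_2,V_3,\dots$.
\end{proof}

With high probability, the pivots hit each of the following sets that has more than $\tau$ elements:
\[
\{x:d_t(x,v),d_t(v,x)\le K/2\},\quad
\{x\in V_j:\pi(x)>i,\ d_t(x,v)\le D\},\quad
\{x\in V_j:\pi(x)<i,\ d_t(v,x)\le D\}.
\]
Indeed, there are polynomially many such sets, and none depends on the pivots. We assume this event. In particular, every live vertex is sparse.

\paragraph{Signatures.}
Let $v$ be sparse at time $t$ and let $r\le3D$. Define an integer interval $I_j(v,t,r)$ as follows. Its left end is the largest $\pi(x)$ over pivots $x\in V_j$ with $d_t(x,v)\le r$, or $1$ if there is none. Its right end is the least $\pi(y)$ over pivots $y\in V_j$ with $d_t(v,y)\le r$, or $n$ if there is none. By Lemma~\ref{lem:ordering}, the interval is nonempty.

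Let $\nu_j$ be the unique element of this interval divisible by the highest power of two. The \emph{signature} is $\nu(v,t,r)=(\nu_1,\dots,\nu_J)$. The intervals shrink as $t$ or $r$ grows, and each change of $\nu_j$ lowers its power of two. So when one of $t,r$ is fixed and the other grows, the signature changes at most $\lambda^2$ times.

\begin{lemma}\label{lem:signature}
Suppose $u$ and $v$ share a group at time $t$. For $r$ uniform in $[D,2D]$, their signatures differ with probability at most $2\lambda^{-45}$.
\end{lemma}

\begin{proof}
Their capped pivot distances differ by at most $24\lambda^2+2\le\lambda^3$. So $I_j(u,t,r)$ and $I_j(v,t,r)$ both contain $I_j(u,t,r+\lambda^3)$ and are contained in $I_j(u,t,r-\lambda^3)$. The signatures agree unless $\nu(u,t,\cdot)$ changes within $\lambda^3$ of $r$. This has probability at most $2\lambda^5/D$.
\end{proof}

Fix $r\in[D,2D]$ and a signature $\nu$, and put $\tau'=2\lambda n/\sqrt s$. Say that $x$ \emph{covers} $v$ if there is a time $t$ at which $v$ has signature $\nu$ and $d_t(x,v)\le D$. Call $x$ a \emph{light source} for $\nu$ if it covers at most $\tau'$ vertices. Define \emph{light sinks} in the same way using $d_t(v,x)$.

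\begin{lemma}\label{lem:light}
For each $\nu$, at most $\tau'$ vertices are neither light sources nor light sinks.
\end{lemma}

\begin{proof}
Call $x\in V_j$ \emph{right} if $\pi(x)>\nu_j$, and \emph{left} if $\pi(x)<\nu_j$. At most $2\tau\lambda\le\tau'/2$ vertices are neither.

Consider the last time at which $v$ has signature $\nu$. No right pivot reaches $v$ within distance $D$ at that time. By the hitting property, at most $\lambda\tau$ right vertices cover $v$. Summing over $v$, at most $n\lambda\tau/\tau'=\tau'/4$ right vertices are not light sources. Symmetrically, at most $\tau'/4$ left vertices are not light sinks.
\end{proof}

We now assemble the hypothesis, using exponential shifts as in \cite{MPX13,PRSTV18}.

\begin{lemma}\label{lem:hindsight}
Suppose that at most $T$ rounds have recorded $m_1$ equality losses and $m_2$ order losses. There is a hypothesis $h^*$ with $F(h^*)\le\lambda^{27}n'$ whose total loss is at most
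\[\lambda^{-35}m_1+\lambda^{-11}m_2+\lambda^{122}n.\]
\end{lemma}

\begin{proof}
Fix the recorded losses. The time of an equality loss is the time of its move, and the time of an order loss is the time at which the filter stopped. Independently draw $r$ uniformly from $[D,2D]$ and $\delta_x\sim\mathrm{Exp}(1)$ for each $x\in V$.

\emph{Leaders and ranks.}
Let $v$ have signature $\nu$ at time $t$. Give each light source $x$ for $\nu$ the score $\delta_x-\lambda^{-48}d_t(x,v)$, and give a dummy candidate $\bot$ the score $0$. The best candidate is the \emph{source leader} of $v$, and its score is $f_{\src}(v,t)$. Define the \emph{sink leader} and $f_{\snk}(v,t)$ from light sinks and $d_t(v,x)$. The \emph{class} of $v$ consists of its signature and its two leaders. Its \emph{rank} is $4\lambda^{12}(f_{\src}-f_{\snk})$.

In one such contest, the two best scores are within $\eps$ with probability at most $2\eps$. If a vertex wins, then conditioned on this and on all other shifts, its margin is $\mathrm{Exp}(1)$. If $\bot$ wins narrowly, some score exceeds $-\eps$ and none exceeds $0$. Given the nonempty set of scores exceeding $-\eps$, this has probability at most $\eps$ by memorylessness.

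\emph{Fixing the randomness.}
Consider a loss whose vertices are both sparse at its time. Call an equality loss \emph{unlucky} if their signatures differ. Call an order loss unlucky if one of their four contests has margin at most $\lambda^{-12}$. These events have probability at most $2\lambda^{-45}$ and $8\lambda^{-12}$, respectively. By Markov's inequality, we can fix an outcome with $0<\delta_x\le\lambda$ for all $x$, at most $6\lambda^{-45}m_1$ unlucky equality losses, and at most $24\lambda^{-12}m_2$ unlucky order losses.

At most $\tau'$ vertices ever belong to any one class. If one of its leaders is a vertex, that leader is light and is within $\lambda^{49}\le D$ of each member in the relevant direction. If both leaders are $\bot$, then no member is a light source or a light sink, since it would beat $\bot$ in its own contest. Lemma~\ref{lem:light} covers this case.

\emph{The hypothesis.}
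Give each copy the signature, class and rank that its vertex has at the copy's first equality or order loss. If there is no such loss, or the vertex is not sparse then, give the copy a private signature, a private class and rank zero. Also give a private class to each copy that appears in no order loss.

Let $X^*$ be the $0/1$ matrix indicating equal signatures, let $Y^*$ indicate equal classes, and let $\mu^*$ be the vector of ranks. A vertex appears in at most one order loss per round, so the blocks of $Y^*$ have size at most $T\tau'=2\lambda^{161}n/B^3\le c$. Also $|\mu^*_\xi|\le4\lambda^{13}$. Thus $h^*$ is a hypothesis. Both matrices have unit diagonal, so all norm losses are zero. Since $\phi_k(x)\le x\ln k+2$, we have $F(h^*)\le\lambda^{27}n'$.

\emph{Outdated copies.}
Divide the sparse times of a vertex into \emph{epochs}, during which its signature, $\lfloor\lambda^{24}f_{\src}\rfloor$ and $\lfloor\lambda^{24}f_{\snk}\rfloor$ stay constant. While the signature is fixed, both scores are nondecreasing and lie in $[0,\lambda]$. So a vertex has at most $3\lambda^{27}$ epochs.

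Call a loss \emph{outdated} if one of its vertices is not sparse, or has changed epoch since the first equality or order loss of its copy. A finished vertex appears in at most one further such loss, at the end of the batch in which it finished. Each epoch change affects at most one copy, and hence at most $Q$ losses. So at most $n+3\lambda^{27}Qn\le\lambda^{108}n$ losses are outdated. Each is at most $2+8\lambda^{13}\le\Lambda$ at $h^*$. Their total is at most $\lambda^{122}n$.

\emph{The remaining losses.}
An equality loss that is not outdated is $2$ if it is unlucky and $0$ otherwise. These losses total at most $\lambda^{-35}m_1$.

Now take an order loss for $(u,v)$ at time $t$ that is not outdated. If the signatures differ, the term $-2\Lambda$ makes the loss negative. Otherwise $u$ and $v$ have the same candidates. Since $d_t(u,v)\le\lambda^{24}$,
\begin{equation}\label{eq:scores}
f_{\src}(v,t)\ge f_{\src}(u,t)-\lambda^{-24},\qquad
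f_{\snk}(u,t)\ge f_{\snk}(v,t)-\lambda^{-24}.
\end{equation}
The four scores used for the copies $\xi,\zeta$ are each within $\lambda^{-24}$ of their values at time $t$. Hence $\mu^*_\zeta-\mu^*_\xi\ge-24\lambda^{-12}$. The loss is therefore at most $24\lambda^{-12}$ if the copies have equal classes, and at most $2+24\lambda^{-12}$ in any case.

Suppose the loss is not unlucky. Each leader of a copy still scores within $\lambda^{-24}$ of the best at time $t$, so it is still the leader. If the source leaders of $u$ and $v$ differ, then at $v$ the winner beats the leader of $u$ by more than $\lambda^{-12}$. The first inequality in \eqref{eq:scores} improves by this amount. Different sink leaders improve the second inequality in the same way. So different classes add $4$ to the bound on $\mu^*_\zeta-\mu^*_\xi$, and the loss is again at most $24\lambda^{-12}$.

These order losses total at most $72\lambda^{-12}m_2\le\lambda^{-11}m_2$.
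\end{proof}

\begin{lemma}\label{lem:rounds}
With high probability, there are fewer than $T$ rounds.
\end{lemma}

\begin{proof}
Suppose $T$ rounds are completed. We have $L_0(h_0)=0$ and $L_T(h_T)\le L_T(h^*)$. Sum Lemma~\ref{lem:gain} over the rounds, apply Lemma~\ref{lem:hindsight}, and divide by $\theta$. After subtracting $\lambda^{-35}m_1+\lambda^{-11}m_2$, each round still contributes at least $P\lambda^{-34}$, apart from retirements. Therefore
\[
TP\lambda^{-34}-72TP/Q\le\lambda^{42}n'+\lambda^{122}n\le2TP\lambda^{-38}+2\lambda^{122}n.
\]
This gives $TP\le4\lambda^{156}n$, contradicting $TP\ge\lambda^{160}n$.
\end{proof}

\subsection{Analysis of size, stability, and running time}\label{sec:cost}

Lemmas~\ref{lem:cover} and \ref{lem:rounds} prove part 1 of Theorem~\ref{thm:cluster}. We now prove the remaining claims.

\paragraph{Size.}
A vertex has at most $\lambda+1$ current nodes, each positioned in $\lambda+1$ cells. This bounds the number of its clusters.

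Fix a cluster. At most $\kappa P$ of its members have a node changed by an output filter, and at most $2P$ have $\|b_v\|\notin[1/2,3]$. Let $U$ be the set of other members. Their anchors lie in one cell, so by \eqref{eq:lower},
\[\|b_u-b_v\|\le2\big(8(\lambda+1)+2\big)/\lambda^2\le1/4\qquad\text{for }u,v\in U.\]
It follows that $\langle b_u,b_v\rangle\ge1/8$. Since $Y\preceq cI$, we get
\[|U|^2/8\le\Big\|\sum_{v\in U}b_v\Big\|^2\le c|U|.\]
The cluster has at most $8c+(\kappa+2)P\le n/(2B)$ vertices, which proves part 2.

\paragraph{Stability.}
We first bound anchor resets by the dyadic argument of Rademacher and Menshov.

\begin{lemma}\label{lem:anchors}
Anchors are reset at most $\lambda^{O(1)}n$ times in total.
\end{lemma}

\begin{proof}
Let $i<j$, with $h_i$ and $h_j$ regular. Apply Lemma~\ref{lem:convex} at both minimizers and add the results:
\[
2\dist^2(h_i,h_j)\le\theta\sum_{\ell\text{ in rounds }i+1,\dots,j}\big(\ell(h_i)-\ell(h_j)\big).
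\]
The absolute value of a loss is at most $O(\Lambda)$ times one plus the sum of the squared norms of its rows. A round has at most $P$ losses and uses each copy at most $Q$ times. By regularity, its total is at most $O(\Lambda QP)$ in absolute value at either hypothesis. Hence
\begin{equation}\label{eq:motion}
\dist^2(h_i,h_j)\le\lambda^{O(1)}P(j-i).
\end{equation}

Number the batches consecutively. Between two settings of the anchor of $\xi$, the vector $b_\xi$ moves by at least $\lambda^{-3}$, by \eqref{eq:upper}. Split that interval of batch numbers into at most $\lambda$ dyadic intervals. Across one of them, $b_\xi$ moves by at least $\lambda^{-4}$. Charge the reset to that interval. Different resets of $\xi$ charge different intervals.

By \eqref{eq:motion}, the squared movements over all copies and all dyadic intervals of one length sum to at most $\lambda^{O(1)}PT$. There are at most $\lambda$ lengths, and $PT=\lambda^{O(1)}n$.
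\end{proof}

The positions of the current nodes of a vertex can gain a new point only through initialization, an anchor reset, a retirement, a new node, a change by an output filter, or the undoing of such a change when a batch ends. In particular, starting a new batch does not otherwise affect them, because an unchanged node sits at its anchor whatever its cell.

Each of these events causes at most $(\lambda+1)^2$ joins. By Lemmas~\ref{lem:output}, \ref{lem:rounds} and \ref{lem:anchors}, the total number of joins is
\[\gamma^2\lambda^{O(1)}(n+TP)\le\kappa n/4.\]
This proves part 3.

\paragraph{Running Time.}
Pivot distances, labels and groups take $n\cdot N^{o(1)}$ time. We find moves by keeping, for each group and coordinate, the values $p(v)_i$ in a balanced search tree. These trees are rebuilt at the start of each batch. The cell graph has $O(\lambda n)$ nodes and edges, so the filters take $n\cdot N^{o(1)}$ time per batch. There are at most $T=N^{o(1)}$ batches.

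It remains to compute the hypothesis. The vector $\mu$ is found coordinate by coordinate. Let $\langle A,X\rangle$ be the $X$-dependent part of $\theta\sum\ell$. Setting the derivative of $L_i$ to zero gives
\[
X^{1/2}=\chi(A),\qquad\chi(z)=\Big(\frac{k}{1+(k-1)e^z}\Big)^{1/2},\qquad k=2n'.
\]
The same formula gives $Y^{1/2}$ with $k=c$ and the corresponding matrix. The matrix $A$ is symmetric, has $O(TP)$ nonzero entries, and has operator norm at most $\lambda^{O(1)}T$.

The function $\chi$ is analytic and bounded by $\sqrt k$ on the strip $|\operatorname{Im}z|\le\pi/2$. By the standard Chebyshev approximation bound for analytic functions, a polynomial of degree $\lambda^{O(1)}T$ approximates it on the spectral interval with error $N^{-20}$. Multiplying this polynomial in $A$ by $\lambda$ Gaussian vectors computes all row sketches, with error at most $N^{-10}$, in $n\cdot N^{o(1)}$ time. Words of $N^{o(1)}$ bits suffice. The errors do not accumulate across rounds, because $h_i$ is defined exactly by the recorded losses. They are absorbed by the slack, at least $\lambda^{-O(1)}$, in the estimates above.

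This completes the proof of Theorem~\ref{thm:cluster}.\qed

\section{Conclusion}\label{sec:conclusion}

Several questions remain.
\begin{enumerate}
\item Can a constant ratio be maintained in $m^{1+\eps}$ total time for every fixed $\eps>0$, matching the static result of \cite{CLRS20}?
\item Can the emulator be replaced by a roundtrip spanner with $n^{1+o(1)}$ edges?
\item Can the oracle be made deterministic, or correct against an adaptive adversary?
\item Is there a filter with polylogarithmic overhead that avoids interior point methods?
\end{enumerate}

\end{document}
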